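# Extended states for decaying random potentials in the full subcritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a conjecture of Bourgain. A lattice Schrödinger operator whose random potential decays like $|x|^{-\alpha}$ has, after a deterministic renormalization of size $O(|x|^{-2\alpha})$, a bounded extended state at the band edge for every $\alpha>0$. This was known for $d\ge5$ and $\alpha>1/4$. We obtain it for $d\ge4$ and $\alpha>0$, and for $d=3$ and $\alpha>1/2$, together with sharp Green function bounds, and we show that this range is optimal. The proof uses a finite expansion with a small remainder, as in the work of Deng, Nahmod and Yue. The same estimates locate the effective band edge of the weakly disordered Anderson model in $d\ge5$ to all orders in the coupling, and give localization up to it.

## 1. Introduction

A random potential decaying like $|x|^{-\alpha}$ lies between the free Laplacian and the Anderson model. In one dimension the spectrum is pure point when $\alpha<1/2$ [KLS]. Bourgain [B1] found that higher dimensions behave differently. For $d\ge5$, $\alpha>1/3$ and small coupling, he added a deterministic potential of size $O(|x|^{-2\alpha})$ and constructed, with high probability, a *proper extended state*: a zero-energy solution uniformly close to $1$. He conjectured that this holds for all $\alpha>0$. The best result so far is $\alpha>1/4$, due to Liu, Shi and Zhang [LSZ].

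The difficulty is that the order of the required expansion grows like $1/\alpha$, and new cancellations must be found at each order. Deng, Nahmod and Yue [DNY] overcame a difficulty of this kind for the nonlinear Schrödinger equation with random data. We use an ansatz shaped like theirs to settle Bourgain's problem.

### 1.1. Setup and main results

Let $d\ge3$, $\langle x\rangle=1+|x|$ and $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$ on $\mathbb Z^d$. Let $G_0$ be the Green function of $-\Delta$. Throughout, the $\omega_x$ are independent real random variables with
$$\mathbb E\,\omega_x=0,\qquad \sup_x\mathbb E|\omega_x|^p<\infty\quad\text{for all }p.$$
A *Green function* of an operator $H$ is a kernel $G$ such that $HG(\cdot,y)=\delta_y$ and $G(x,y)\to0$ as $x\to\infty$.

#### 1.1.1. Decaying potentials

For $\kappa>0$ and deterministic real functions $v,W$, consider
$$H=-\Delta+\kappa v_x\omega_x+W(x),\qquad |v_x|\le\langle x\rangle^{-\alpha}.\tag{1.1}$$
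Set
$$\alpha_c=\max\Big(0,\frac{4-d}2\Big),\qquad\beta=\alpha-\alpha_c .$$

**Theorem 1.1.** *Let $\alpha_c<\alpha<1$ and $0<\gamma<\beta$. There are deterministic functions $W_2,\dots,W_K$, defined by (3.1), with $|W_k(x)|\lesssim\langle x\rangle^{-2\alpha}$, such that the following holds for $W=\sum_{k=2}^K\kappa^kW_k$.*

1. *Let $\kappa$ be small. Outside an event of probability $O_q(\kappa^q)$ for every $q$, we have $H\ge0$, there is a solution of $H\zeta=0$ with*
$$|\zeta(x)-1|\le C\sqrt\kappa\,\langle x\rangle^{-\gamma},$$
*and $H$ has a Green function satisfying*
$$C^{-1}\langle x-y\rangle^{2-d}\le G(x,y)\le C\langle x-y\rangle^{2-d}.$$

2. *Let $\kappa$ be arbitrary. For all real $t$ outside a countable set, $H_t=H+t\langle x\rangle^{-3}$ almost surely has finitely many negative eigenvalues, a unique solution of $H_t\zeta=0$ with $\zeta\to1$ at infinity, and a Green function with $|G(x,y)|\le C(\omega)\langle x-y\rangle^{2-d}$.*

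Part (1), with $d\ge5$ and Bernoulli variables, is Bourgain's conjecture. Faster decay is covered by decreasing $\alpha$. The lower bound on $\alpha$ cannot be improved.

**Theorem 1.2.** *Let $0\le\alpha\le\alpha_c$ and $v_x=\langle x\rangle^{-\alpha}$, and let the $\omega_x$ be uniform in $\{\pm1\}$. For any $\kappa>0$ and any deterministic $W$, almost surely $H\zeta=0$ has no solution with $0<\inf\zeta\le\sup\zeta<\infty$.*

#### 1.1.2. Homogeneous potentials

Let $H_\lambda=-\Delta+\lambda\omega$, where the $\omega_x$ are i.i.d. and bounded, with variance one. Write $\mathcal N_\lambda$ for the integrated density of states.

**Theorem 1.3.** *Let $d\ge5$. There are real numbers $e_2=-G_0(0),e_3,e_4,\dots$, depending only on $d$ and the law of $\omega_0$, with the following property. Put $E_K=\sum_{k=2}^Ke_k\lambda^k$. For each $K\ge2$ and $0<\lambda\le\lambda_0(K)$:*

1. *$\mathcal N_\lambda(E_K-\lambda^K)=O_q(\lambda^q)$ for every $q$, while*
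$$\mathcal N_\lambda(E)=\big(1+O(\sqrt\lambda)\big)\,\mathcal N_0(E-E_K)\qquad\text{for all }E\ge E_K+\lambda^K.$$

2. *If $\omega_0$ has a bounded density, then almost surely the spectrum in $(-\infty,E_K-\lambda^K]$ is pure point, with exponentially decaying eigenfunctions.*

**Remark 1.4.** The spectrum of $H_\lambda$ begins at $\lambda\min\operatorname{supp}\omega_0$, far below $E_K$. Theorem 1.3 identifies, to every order in $\lambda$, the energy where the sparse tail ends and the bulk begins. It makes no claim about the spectral type above that energy.

### 1.2. The scaling

We explain the threshold heuristically. At length $R$ the kinetic energy is $R^{-2}$, so a deterministic potential is negligible only if $\alpha>2$. The average of the random potential over a ball of radius $R$ has size $R^{-\alpha-d/2}$, which is negligible if $\alpha>(4-d)/2$. Decay is also needed in every dimension, to suppress rare wells.

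The terms of order $k\ge2$ in the potential have nonzero means, of size about $R^{-k\alpha}$. These must be cancelled by $W$ until $k\alpha>2$.

### 1.3. Earlier works

Bourgain [B1] renormalized the Born series to fourth order and estimated its terms by decoupling. Liu, Shi and Zhang [LSZ] went to sixth order. For $d\ge5$, $\alpha>1/4$, Bernoulli variables and small $\kappa$, they constructed an extended state and proved $|G(x,y)|\lesssim\langle x-y\rangle^{2-d+\varepsilon}$. They also identified a sixth-order operator that obstructs their method for $\alpha\le1/6$. For general $\alpha>0$, Bourgain [B2] outlined a proof of the absence of dynamical localization.

For homogeneous weak disorder, localization near the edge was studied by Aizenman [A] and Klopp [Kl]. In $d=3$, following Spencer, Elgart [E] reached $E\le-G_0(0)\lambda^2-\lambda^{4-\varepsilon}$. We know of no earlier result valid to all orders. The recent preprint [O] concerns the complementary question of absolutely continuous spectrum on an interval independent of $\lambda$, and is not used here.

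### 1.4. The method

In [DNY] the solution is a finite sum of multilinear random expressions plus a small remainder, and the number of terms grows as one approaches criticality. The coefficient tensors are never evaluated. A few of their norms are propagated by induction through two operations. *Merging* builds higher order tensors from lower order ones. *Trimming* contracts a tensor against independent random variables and gains a square root.

We likewise use a finite expansion, with bounds propagated by induction, for $\varphi=\log\zeta=\sum_k\kappa^k\varphi_k$. It suffices to follow tensors with one free input $z$, namely the change of $\varphi_k(x)$ when $\omega_z$ is resampled. They loosely resemble the random averaging operators in [DNY], and we use the words merging and trimming by analogy. The square root gain comes from a martingale inequality, Lemma 2.2.

The main new point is a closed merging rule, (4.2), for these tensors. It comes from the ground state transform and has divergence form. It therefore supplies, at every order, the two derivatives that [B1] and [LSZ] extract term by term.

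Other ingredients have their own history. The ground state transform is classical, and exponential transforms were used for singular random potentials by Hairer and Labbé [HL]. Choosing counterterms by centering is the BPHZ prescription [BHZ]. Estimating a field by its sensitivity to one variable is standard in stochastic homogenization [GO], and is the basis of the diagram-free approach to regularity structures in [LOTT], which is close in spirit to Section 4.

Section 2 collects preliminaries. Section 3 gives the ansatz and the a priori estimates, which are proved in Section 4. Section 5 proves the theorems.

## 2. Preliminaries

### 2.1. Notation

We write $\nabla$ for the vector of forward differences, so that $-\Delta=\nabla^*\nabla$. Put
$$m(x,z)=\min(\langle x\rangle,\langle z\rangle).$$
Let $\omega'$ be an independent copy of $\omega$. For $F=F(\omega)$, let $F^z$ be the result of replacing $\omega_z$ by $\omega_z'$.

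For a random $X(x,z)$ and a deterministic $Y(x,z)$, we write $X\prec Y$ if
$$\|X\|_{L^p(\mathbb P)}\le C_{p,\varepsilon}\big(\langle x\rangle\langle z\rangle\big)^\varepsilon\, Y\qquad\text{for all }p<\infty,\ \varepsilon>0 .$$
If only one variable is present, the other is omitted from the right side. The constants may depend on the order $k$, but not on the choice of $v$ in (1.1). By Hölder's inequality, such bounds can be multiplied.

### 2.2. Elliptic estimates

We have [LL, §4.3]
$$|\nabla^jG_0(x)|\lesssim\langle x\rangle^{2-d-j},\qquad j=0,1,2.\tag{2.1}$$
For a symmetric function $a$ on edges, let
$$L_af(x)=\sum_{y\sim x}a(x,y)\big(f(x)-f(y)\big)=\nabla^*a\nabla f(x).$$
Suppose $A^{-1}\le a\le A$. By the Gaussian heat kernel bounds of [D], $L_a$ has a Green function with
$$\mathcal G_a(x,y)\asymp_{A,d}\langle x-y\rangle^{2-d}.\tag{2.2}$$

For $H=-\Delta+V$ and any function $\zeta$, direct computation gives
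$$\zeta\,H(\zeta f)=L_af+(\zeta H\zeta)f,\qquad a(x,y)=\zeta(x)\zeta(y).\tag{2.3}$$
This identity also holds for formal power series. It has the following consequence.

**Lemma 2.1.** *If $H\zeta=0$ and $A^{-1}\le\zeta\le A$, then $H\ge0$, and $H$ has the Green function $\zeta(x)\mathcal G_a(x,y)\zeta(y)\asymp_{A,d}\langle x-y\rangle^{2-d}$.*

### 2.3. Square root cancellation and two sums

**Lemma 2.2.** *For $p\ge2$, $F\in L^p$ and a finite set $B$,*
$$\|F-\mathbb EF\|_p^2\le C_p\sum_z\|F^z-F\|_p^2,\qquad \|F-\mathbb E(F\mid\omega_B)\|_2^2\le\sum_{z\notin B}\|F^z-F\|_2^2 .$$

*Proof.* Enumerate the sites as $z_1,z_2,\dots$, beginning with $B$. The increments of the Doob martingale are $\mathbb E(F-F^{z_n}\mid\omega_{z_1},\dots,\omega_{z_n})$. The first bound follows from the inequalities of Burkholder, Minkowski and Jensen. The second follows from orthogonality. ∎

**Lemma 2.3.** *Let $0\le s\le2$ and $j\in\{0,1\}$, and let $\varepsilon>0$ be small. Then*
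$$\sum_y\langle x-y\rangle^{1-d-j}\langle y-z\rangle^{1-d}m(y,z)^{-s}\langle y\rangle^\varepsilon\lesssim\big(\langle x\rangle\langle z\rangle\big)^{3\varepsilon}\langle x-z\rangle^{2-d-j}m(x,z)^{-s}.\tag{2.4}$$
*If $\alpha\ge0$ and $2\alpha>4-d$, then with $R=\langle x\rangle$,*
$$\sum_z\langle z\rangle^{\varepsilon-2\alpha}\langle x-z\rangle^{4-2d-2j}m(x,z)^{-2s}\lesssim R^{2\varepsilon}\big(R^{4-2d-2j}+R^{-2\alpha-2s}+R^{4-d-2j-2\alpha-2s}\big).\tag{2.5}$$

*Proof.* For (2.4), write $m=m(x,z)$. In the region $\langle y\rangle\ge m/4$ we have $m(y,z)\ge m/4$. There we use $\langle y\rangle\le\langle z\rangle\langle y-z\rangle$ and the convolution bound
$$\sum_y\langle x-y\rangle^{1-d-j}\langle y-z\rangle^{1-d+\varepsilon}\lesssim\langle x-z\rangle^{2-d-j+\varepsilon}\log(2+|x-z|).$$
The region $\langle y\rangle<m/4$ contributes at most $C\langle x\rangle^{1-d-j}\langle z\rangle^{1-d}m^{d-s+\varepsilon}$. This is acceptable because
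$$\langle x\rangle^{1-d-j}\langle z\rangle^{1-d}m^d\le\max(\langle x\rangle,\langle z\rangle)^{2-d-j}\lesssim\langle x-z\rangle^{2-d-j}.$$

For (2.5), split into $\langle z\rangle\le R/2$, $R/2<\langle z\rangle\le2R$ and $\langle z\rangle>2R$. Up to a factor $R^{2\varepsilon}$, these contribute
$$R^{4-2d-2j}(1+R^{d-2\alpha-2s}),\qquad R^{-2\alpha-2s}(1+R^{4-d-2j}),\qquad R^{4-d-2j-2\alpha-2s}.$$
The last sum converges once $\varepsilon<2\alpha+d-4$. ∎

## 3. The ansatz

### 3.1. Construction

For $\zeta=e^\varphi$, the equation $H\zeta=0$ reads
$$\Delta\varphi+N(\varphi)=\kappa v\omega+W,\qquad N(\varphi)(x)=\sum_{y\sim x}\sum_{n\ge2}\frac{(\varphi(y)-\varphi(x))^n}{n!}.$$
Insert the formal series $\varphi=\sum_{k\ge1}\kappa^k\varphi_k$, and let $N_k$ be the coefficient of $\kappa^k$ in $N(\varphi)$. It is a polynomial in $\nabla\varphi_1,\dots,\nabla\varphi_{k-1}$. We require
$$\Delta\varphi_1=v\omega,\qquad W_k=\mathbb EN_k,\quad-\Delta\varphi_k=N_k-W_k\quad(k\ge2),\qquad\mathbb E\varphi_k=0.\tag{3.1}$$
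For example, $\varphi_1=-G_0*(v\omega)$ and
$$W_2(x)=\frac12\sum_{y\sim x}\sum_z\big(G_0(y-z)-G_0(x-z)\big)^2v_z^2\,\mathbb E\omega_z^2.\tag{3.2}$$

### 3.2. The a priori estimates

Define
$$S=\min(2,d-2),\qquad s_k=\min(k\beta,S),\qquad P_{j,k}(x,z)=\langle z\rangle^{-\alpha}\langle x-z\rangle^{2-d-j}m(x,z)^{-s_{k-1}}.$$
We repeatedly use $s_i+s_l\ge s_{i+l}$ and $\alpha\ge\beta\ge s_1$.

**Proposition 3.1.** *Let $0\le\alpha<1$ and $2\alpha>4-d$. There is a unique family of random fields $\varphi_k$ that solves (3.1) and satisfies, for all $k\ge1$,*
$$\varphi_k(x)\prec\langle x\rangle^{-s_k},\qquad\nabla\varphi_k(x)\prec\langle x\rangle^{-\alpha-s_{k-1}},\tag{3.3}$$
$$\nabla^j(\varphi_k^z-\varphi_k)(x)\prec P_{j,k}(x,z),\qquad j=0,1.\tag{3.4}$$
*If $d\ge5$, $v\equiv1$ and the $\omega_x$ are i.i.d., then the $\varphi_k$ are jointly stationary and each $W_k$ is constant.*

### 3.3. The remainder

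Fix $K\ge2$ and put
$$\Phi=\sum_{k\le K}\kappa^k\varphi_k,\qquad Z=e^\Phi,\qquad W=\sum_{k=2}^K\kappa^kW_k .$$
By (3.1),
$$HZ=\mathcal RZ,\qquad\mathcal R=\sum_{k=2}^K\kappa^kN_k-N(\Phi).\tag{3.5}$$
Taylor's formula expresses $\mathcal R(x)$ as a bounded number of terms of two kinds, with all gradients taken on edges containing $x$:

- **(R1)** constant multiples of $\prod_{i=1}^n\kappa^{k_i}\nabla\varphi_{k_i}$, where $2\le n\le K$, $k_i\le K$ and $\sum k_i\ge K+1$;
- **(R2)** terms bounded by $|\nabla\Phi|^{K+1}e^{|\nabla\Phi|}$.

The decay of such products follows from (3.3) and the inequality
$$\sum_{i=1}^n(\alpha+s_{k_i-1})\ge2\alpha+s_{k-2},\qquad n\ge2,\quad k=\sum k_i .\tag{3.6}$$
To verify it, bound $n-2$ of the copies of $\alpha$ below by $s_1$ and use subadditivity.

## 4. Proof of Proposition 3.1

In Sections 4.1–4.3 we assume that $v$ has finite support, and prove bounds independent of that support.

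Define $\varphi_1=-G_0*(v\omega)$ and $\varphi_k=G_0*(N_k-W_k)$. By induction and (2.1), $\varphi_k(x)$ is a polynomial of degree at most $k$ in finitely many $\omega_z$. Its coefficients are $O_v(\langle x\rangle^{2-d})$, and those of $\nabla\varphi_k$ are $O_v(\langle x\rangle^{1-d})$. Indeed, the coefficients of $N_k$ are then $O_v(\langle x\rangle^{2-2d})$, and $2d-2>d$. All sums below therefore converge absolutely, and (3.1) holds.

### 4.1. The merging rule

Work with formal series in $\kappa$, and write $[\,\cdot\,]_k$ for the coefficient of $\kappa^k$. Set
$$\zeta=e^\varphi,\qquad V=\kappa v\omega+\sum_{k\ge2}\kappa^kW_k .$$
Then $(-\Delta+V)\zeta=0$. Since the $W_k$ are deterministic, resampling $\omega_z$ changes $V$ only at $z$. Hence
$$(-\Delta+V)\zeta^z=\kappa v_z(\omega_z-\omega_z')\,\zeta^z(z)\,\delta_z .$$

Fix $z$ and write $\zeta^z=\zeta\cdot(1+f)$, where $f=\sum_{k\ge1}\kappa^kf_k$. By (2.3),
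$$L_af=\kappa v_z(\omega_z-\omega_z')\,\zeta(z)\zeta^z(z)\,\delta_z,\qquad a(x,y)=\zeta(x)\zeta(y).\tag{4.1}$$
Put
$$b_i=[a]_i,\qquad c_k=v_z(\omega_z-\omega_z')\,[\zeta(z)\zeta^z(z)]_{k-1}.$$
Comparing coefficients in (4.1) and inverting $-\Delta$ gives
$$f_k=c_k\,G_0(\cdot-z)-\sum_{i=1}^{k-1}(\nabla^*G_0)*\big(b_i\nabla f_{k-i}\big).\tag{4.2}$$
The inversion is legitimate because both sides have the same Laplacian and tend to zero at infinity.

We now prove (3.3), (3.4) and
$$\nabla^jf_k(x)\prec P_{j,k}(x,z),\qquad j=0,1,\tag{4.3}$$
by induction on $k$. Assume that they hold at all orders below $k$. For $k=1$ nothing is assumed.

### 4.2. Merging estimates

For $i<k$, the coefficient $b_i$ is a sum of products of fields $\varphi_l$ with total order $i$. Thus $b_i(y)\prec\langle y\rangle^{-s_i}$ on edges containing $y$. Since $\varphi^z$ has the same law as $\varphi$, we likewise have $c_k\prec\langle z\rangle^{-\alpha-s_{k-1}}$. By (2.1), the first term of (4.2) satisfies (4.3).

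For the other terms, the induction hypothesis gives
$$b_i\nabla f_{k-i}(y)\prec\langle y\rangle^{-s_i}P_{1,k-i}(y,z)\le\langle z\rangle^{-\alpha}\langle y-z\rangle^{1-d}m(y,z)^{-s_{k-1}}.$$
The kernel of $\nabla^j\nabla^*G_0$ is $O(\langle x-y\rangle^{1-d-j})$. Minkowski's inequality and (2.4) now prove (4.3) at order $k$.

Next, $\varphi^z-\varphi=\log(1+f)$. So $\varphi_k^z-\varphi_k$ is a linear combination of products $f_{k_1}\cdots f_{k_n}$ with $\sum k_i=k$. By (4.3), and since $\langle z\rangle^{-\alpha}\le m(x,z)^{-s_1}$, we have
$$f_i(x)\prec m(x,z)^{-s_i},\qquad i\le k.\tag{4.4}$$
In each product, estimate one factor by (4.3) and the others by (4.4). When $j=1$, first apply the discrete Leibniz rule and use (4.3) on the differentiated factor. Shifts by one site affect only the constants. This proves (3.4) at order $k$.

### 4.3. Trimming estimates

The variables $\nabla^j\varphi_k(x)$ are centered. Lemma 2.2, (3.4) and (2.5) give, with $R=\langle x\rangle$ and $s=s_{k-1}$,
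$$\nabla^j\varphi_k(x)\prec R^{2-d-j}+R^{-\alpha-s}+R^{(4-d)/2-j-\alpha-s}.$$
For $j=0$, the right side is $O(R^{2-d}+R^{-\beta-s})$, which is $O(R^{-s_k})$. For $j=1$ it is $O(R^{-\alpha-s})$, because $\alpha+s\le1+S\le d-1$. This proves (3.3) and closes the induction.

### 4.4. Passing to the limit

For general $v$, let $\varphi_k^{(n)}$ be the fields associated with $v\mathbf 1_{|x|\le n}$. Fix $k$ and $x$, and let $B$ be a large ball.

By Lemma 2.2, (3.4) and the convergence of the sum in (2.5),
$$\sup_n\big\|\varphi_k^{(n)}(x)-\mathbb E\big(\varphi_k^{(n)}(x)\mid\omega_B\big)\big\|_2\to0\qquad\text{as }B\uparrow\mathbb Z^d.$$
For fixed $B$, the conditional expectations form a bounded set in the finite-dimensional space of polynomials of degree at most $k$ in $\omega_B$. Hence $(\varphi_k^{(n)}(x))_n$ is precompact in $L^2$.

A diagonal subsequence converges in $L^2$ for all $k$ and $x$. By the uniform moment bounds, it converges in every $L^p$, $p<\infty$. The equations (3.1) are local, so the limit satisfies them, together with (3.3) and (3.4).

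For uniqueness, suppose that two such families agree below order $k$. Their difference at order $k$ is an $L^2(\mathbb P)$-valued harmonic function of sublinear growth. By Liouville's theorem it equals a random variable $c$ that does not depend on $x$. Letting $x\to\infty$ in (3.4) shows that $c^z=c$ for every $z$. Lemma 2.2 then gives $c=\mathbb Ec=0$.

Finally, in the homogeneous case, a simultaneous translation of $x$ and $\omega$ preserves (3.1), (3.3) and (3.4). Uniqueness implies stationarity. ∎

## 5. Proof of the main results

### 5.1. Proof of Theorem 1.1

Choose $K\ge2$ with $(K-1)\beta\ge S$, and use the notation of Section 3.3.

The bound $|W_2|\lesssim\langle x\rangle^{-2\alpha}$ follows from (3.2) and (2.1). For $k\ge3$, (3.3) and (3.6) give $|W_k|\lesssim\langle x\rangle^{-2\alpha-s_{k-2}+\varepsilon}$. This suffices because $s_{k-2}>0$. By Borel–Cantelli, the potential of $H$ almost surely tends to zero, so $H$ is bounded.

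*Step 1: pathwise bounds.* Fix $\varepsilon>0$ with $\varepsilon\le\beta-\gamma$ and $(K+1)\varepsilon\le\beta$. Let
$$\Xi=1+\max_{k\le K}\sup_x\Big(\langle x\rangle^{s_k-\varepsilon}|\varphi_k(x)|+\langle x\rangle^{\alpha+s_{k-1}-\varepsilon}|\nabla\varphi_k(x)|\Big).$$
Bounding the supremum by an $\ell^p$ sum with $p$ large, (3.3) shows that $\Xi$ has all moments finite.

By (3.6), the terms (R1) decay with exponent at least $2\alpha+S-K\varepsilon$. The terms (R2) decay with exponent $(K+1)(\alpha-\varepsilon)\ge2\alpha+S-(K+1)\varepsilon$. In every dimension, $2\alpha+S=2+2\beta$. Therefore
$$|\Phi(x)|\le M\langle x\rangle^{-\gamma},\qquad|\mathcal R(x)|\le M\langle x\rangle^{-2-\beta}.\tag{5.1}$$
Here $M$ is almost surely finite, and $M\lesssim\kappa\Xi$ when $\kappa\Xi\le1$.

In particular, $Z$ is bounded above and below, and tends to $1$. Put $a(x,y)=Z(x)Z(y)$ and $U=Z^2\mathcal R$. By (2.3) and (3.5),
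$$Z\,H(Zf)=(L_a+U)f.\tag{5.2}$$
Since $0<\beta<d-2$, (2.2) gives
$$\sum_y\mathcal G_a(x,y)\langle y\rangle^{-2-\beta}\lesssim_M\langle x\rangle^{-\beta}.\tag{5.3}$$

*Step 2: small coupling.* The event $\Xi>\kappa^{-1/2}$ has probability $O_q(\kappa^q)$. Outside it, $M\lesssim\sqrt\kappa$, and $\mathcal G_aU$ has norm $O(\sqrt\kappa)$ on $\ell^\infty$. Thus $f=(1+\mathcal G_aU)^{-1}1$ exists and satisfies
$$(L_a+U)f=0,\qquad|f-1|\lesssim\sqrt\kappa\,\langle x\rangle^{-\beta}.$$
The function $\zeta=Zf$ is the required solution. Lemma 2.1 gives the rest of part (1).

*Step 3: excluding decaying solutions.* Let $\kappa$ be arbitrary, and put $U_t=U+tZ^2\langle x\rangle^{-3}$. By (5.3), $\mathcal G_aU_t$ is compact on the space $c_0$ of functions vanishing at infinity. The kernel of $1+\mathcal G_aU_t$ consists exactly of the solutions of $(L_a+U_t)u=0$ in $c_0$.

Choose a ball $B$ such that $U_*=|U|\mathbf 1_{B^c}$ satisfies $\|\mathcal G_aU_*\|_{\ell^\infty\to\ell^\infty}\le1/2$. For large $t$ we have $U_t\ge-U_*$, so any such solution obeys $L_a|u|\le U_*|u|$. The maximum principle gives $|u|\le\mathcal G_a(U_*|u|)$, and hence $u=0$.

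By the analytic Fredholm theorem, for almost every $\omega$ the set of $t$ with nontrivial kernel is locally finite. Only countably many $t$ can belong to this set with positive probability. Otherwise infinitely many $t$ in some compact interval would each do so with probability at least some $c>0$, contradicting local finiteness. Fix any other $t$. Then almost surely $H_t$ has no nonzero null solution in $c_0$.

*Step 4: a finite rank correction.* Choose a ball $B$ for which $\mathcal G_aU_t\mathbf 1_{B^c}$ has norm at most $1/4$ on $\ell^\infty$. Set
$$\zeta'=Z\,(1+\mathcal G_aU_t\mathbf 1_{B^c})^{-1}1,\qquad Q=Z^{-2}U_t\mathbf 1_B .$$
Then $\zeta'$ is bounded above and below, tends to $1$, and solves $(H_t-Q)\zeta'=0$. By Lemma 2.1, $H_t-Q$ is nonnegative and has a Green function $G'\asymp\langle x-y\rangle^{2-d}$. Since $Q$ has finite rank, $H_t$ has finitely many negative eigenvalues.

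The matrix $1+QG'$ is invertible on functions supported in $B$. Indeed, a null vector $q\ne0$ would give the nonzero solution $G'q\in c_0$ of $H_tu=0$. Define
$$\zeta=\zeta'-G'(1+QG')^{-1}Q\zeta',\qquad G=G'-G'(1+QG')^{-1}QG'.$$
Then $H_t\zeta=0$, $\zeta\to1$ and $H_tG(\cdot,y)=\delta_y$. The correction to $G'$ is $O(\langle x\rangle^{2-d}\langle y\rangle^{2-d})$, hence $O(\langle x-y\rangle^{2-d})$. Uniqueness follows from Step 3. ∎

### 5.2. Proof of Theorem 1.2

Fix $A>1$. Let $\mathcal A$ be the set of $\omega$ for which there is a solution with $A^{-1}\le\zeta\le A$. This set is closed, by compactness. It suffices to show that $\mathbb P(\mathcal A)=0$.

Suppose that $\omega,\widetilde\omega\in\mathcal A$, and that $\widetilde\omega$ is obtained from $\omega$ by changing $-1$ to $+1$ on a finite set $D$. Let $\zeta,\widetilde\zeta$ be the corresponding solutions. By (2.3), $f=\widetilde\zeta/\zeta$ satisfies $L_af=-\mu$, where $\mu=2\kappa v\zeta\widetilde\zeta\,\mathbf 1_D$.

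The function $f+\mathcal G_a\mu$ is $L_a$-harmonic, so the maximum principle bounds it by $\sup f\le A^2$. By (2.2),
$$\sup_x\sum_{z\in D}\langle x-z\rangle^{2-d}\langle z\rangle^{-\alpha}\le C_*,\qquad C_*=C_*(A,\kappa,d).\tag{5.4}$$
For each $\delta>0$, choose an event $\mathcal C$ that depends on finitely many sites and satisfies $\mathbb P(\mathcal A\triangle\mathcal C)\le\delta$.

*The case $\alpha=0$.* Take a box $D$ so large that (5.4) fails. Its size does not depend on $\delta$. Translate it away from the sites that determine $\mathcal C$, and let $\omega^\pm$ be $\omega$ with its values on $D$ replaced by $\pm1$. The configurations $\omega^+$ and $\omega^-$ cannot both lie in $\mathcal A$. Hence
$$\mathbb P(\mathcal C)\le\sum_\pm\mathbb P(\omega^\pm\in\mathcal C\setminus\mathcal A)\le2^{|D|+1}\delta .$$
Letting $\delta\to0$ gives $\mathbb P(\mathcal A)=0$.

*The case $d=3$, $\alpha\le1/2$.* Put $w_z=\langle z\rangle^{-1-\alpha}$ and $\sigma_n^2=\sum_{|z|\le n}w_z^2$, so that $\sigma_n\to\infty$. Form $\widetilde\omega$ by changing each $-1$ in $\{|z|\le n\}$ to $+1$, independently, with probability $p_z=w_z/\sigma_n$.

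The sum $\sum_{z\in D}w_z$ has mean $\sigma_n/2$ and variance at most $\sigma_n$. By (5.4), $\mathbb P(\omega\in\mathcal A,\ \widetilde\omega\in\mathcal A)\to0$.

The law of $\widetilde\omega$ has density $\prod_{|z|\le n}(1+p_z\omega_z)$, whose squared $L^2$ norm is at most $e$. Also, the probability of changing any site that determines $\mathcal C$ tends to zero. Thus
$$\mathbb P(\omega\in\mathcal A,\ \widetilde\omega\notin\mathcal A)\le\delta+o(1)+\sqrt{e\delta}.$$
Let $n\to\infty$ and then $\delta\to0$. ∎

### 5.3. Proof of Theorem 1.3

Apply Proposition 3.1 with $v\equiv1$ and $\kappa=\lambda$, and set $e_k=-W_k$. By (3.2), $W_2=\|\nabla G_0\|_2^2=G_0(0)$. Equation (3.5) becomes $(H_\lambda-E_K)Z=\mathcal RZ$.

*Step 1: eigenvalues in a box.* Let $\Lambda=[-L,L]^d\cap\mathbb Z^d$, where $L$ is the integer part of a fixed negative power of $\lambda$. Put $\varepsilon=1/(8K+8)$. Let $\mathcal E$ be the event that $|\varphi_k|\le\lambda^{-\varepsilon}$ on $[-L-1,L+1]^d$ for all $k\le K$. By stationarity and Markov's inequality,
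$$\mathbb P(\mathcal E^c)=O_q(\lambda^q)\qquad\text{for every }q.$$
On $\mathcal E$ we have $|\Phi|\lesssim\lambda^{1-\varepsilon}$ in the larger box. By (R1) and (R2), $|\mathcal R|\le\lambda^{K+1/2}$ on $\Lambda$ when $\lambda$ is small.

For real $u$ supported in $\Lambda$, (2.3) gives
$$\langle Zu,(H_\lambda-E_K)Zu\rangle=\sum a|\nabla u|^2+\sum\mathcal RZ^2u^2 .$$
Let $\mu_n$ and $\mu_n^0$ be the ordered eigenvalues of the restrictions of $H_\lambda$ and $-\Delta$ to $\Lambda$. The min-max principle shows that, on $\mathcal E$,
$$|\mu_n-E_K-\mu_n^0|\le\sqrt\lambda\,\mu_n^0+\lambda^{K+1/2}\qquad\text{for all }n.\tag{5.5}$$

*Step 2: the density of states.* Cutting the lattice into translates of $\Lambda$ is a perturbation of relative rank $O(1/L)$. Thus $\mathcal N_\lambda(E)$ differs from $|\Lambda|^{-1}\mathbb E\#\{n:\mu_n\le E\}$ by $O(1/L)$, and the same holds for $-\Delta$.

Take $L\sim\lambda^{-q}$. The first assertion of (1) follows at once from (5.5). For $t=E-E_K\ge\lambda^K$, (5.5) gives
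$$\mathcal N_0\big((1-3\sqrt\lambda)t\big)-O(\lambda^q)\le\mathcal N_\lambda(E)\le\mathcal N_0\big((1+3\sqrt\lambda)t\big)+O(\lambda^q).$$
The free density of states satisfies $\mathcal N_0(t)\gtrsim\min(t,1)^{d/2}$ and $t\mathcal N_0'(t)\lesssim\mathcal N_0(t)$. Choosing $q>Kd/2+1$ completes the proof of (1).

*Step 3: localization.* We use two standard facts from the fractional moment method, valid when the single-site law has a bounded, compactly supported density [ASFH]. Write $G_{\Lambda'}$ for the resolvent of the restriction of $H_\lambda$ to $\Lambda'$.

- One has $\mathbb E|G_{\Lambda'}(x,y;E)|^{1/2}\lesssim\lambda^{-1/2}$.
- There is $c>0$ with the following property for $\lambda\le1$. Suppose that for some $L$ and all $E$ in a compact interval,
$$\max_{\Lambda'\subset\Lambda}\ \max_{|u|_\infty=L}\mathbb E|G_{\Lambda'}(0,u;E)|^{1/4}\le c\lambda L^{-3d}.\tag{5.6}$$
Then the spectrum in that interval is almost surely pure point, with exponentially decaying eigenfunctions.

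The second fact is a weakened form of the finite-volume criterion of [ASFH].

Take $L\sim\lambda^{-K-1}$ and $E\le E_K-\lambda^K$. On $\mathcal E$, (5.5) shows that every restriction to $\Lambda'\subset\Lambda$ is at least $E+\lambda^K/2$. The Combes–Thomas estimate gives
$$|G_{\Lambda'}(0,u;E)|\lesssim\lambda^{-K}e^{-c'/\lambda}.$$
By Cauchy–Schwarz, $\mathcal E^c$ contributes $O(\lambda^{-1/4}\,\mathbb P(\mathcal E^c)^{1/2})$ to the expectation in (5.6). Both contributions are smaller than any power of $\lambda$. Hence (5.6) holds for small $\lambda$, which proves (2). ∎

## 6. Final remarks

### 6.1. Comparison with the dispersive setting

For the equation in [DNY], Wick ordering suffices throughout the subcritical range. Here the number of counterterms grows as $\alpha\downarrow\alpha_c$. No analysis of individual counterterms is needed, because they are deterministic and so drop out of (4.1).

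### 6.2. Future directions

Our counterterms are explicit, but they depend nonlocally on $v$. We have not proved that they can be replaced by the values $-e_kv_x^k$ suggested by Theorem 1.3.

**Open problem 1.** For $d\ge5$, i.i.d. variables and $v_x=\langle x\rangle^{-\alpha}$, does Theorem 1.1 hold with $W(x)=-\sum_{k=2}^Ke_k(\kappa v_x)^k$?

We have also not tracked the dependence of the constants on $k$, which matters for envelopes that decay more slowly than any power.

**Open problem 2.** Find the borderline logarithmic decay in Theorem 1.1 for $d\ge4$.
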